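\documentclass[11pt]{article}

\usepackage{amssymb, amsfonts, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{review}[theorem]{Review}
\numberwithin{equation}{section}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cPb}{\overline{\mathcal P}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\ee}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\nul}{\operatorname{null}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\newsec}[1]{\stepcounter{section}\vspace{10pt}
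\begin{center}{\bf\large \thesection. #1}\end{center}}

\begin{document}

\begin{center}
{\bf\Large The S-transform inside the spectrum, and the Brown}

\vspace{6pt}

{\bf\Large measure of products and sums of free operators}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
Let $a$ and $b$ be $*$-free non-scalar operators in a tracial
$W^*$-probability space. The $S$-transform gives the moments of $ab$,
but in general not its Brown measure. We attach to each operator a
function on the positive $2\times2$ matrices, and prove that the
Fuglede--Kadison determinants of $ab-z$ and $a+b-z$ are found by
minimizing the sum of two such functions. This gives the Lebesgue
decomposition of both Brown measures, with no further assumption on
$a$ and $b$. Each consists of finitely many atoms, a real-analytic
density on an open subset of the plane, and a density with respect to
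arc length on an explicit curve. The last part can occur only when $a$
and $b$ are both normal, with spectra on lines or circles. As an
application we compute the Brown measure of $x+iy$, and the non-real
part of the Brown measure of $xy$, for free selfadjoint $x$ and $y$.
\end{abstract}

\newsec{Introduction}

\noindent
This paper studies the spectral distribution of the product and of the
sum of two free operators which are otherwise arbitrary.

The classical tool for products is Voiculescu's $S$-transform
\cite{V87}, which satisfies $S_{ab}=S_aS_b$ for free $a,b$. The way
back from $1/S$ to moments is well understood. Dykema \cite{D07} wrote
it as a sum over non-crossing linked partitions, and Nica \cite{N10}
recast that sum by means of the partial order $\ll$ on $NC(n)$. If
$a,b$ are selfadjoint and one of them is positive, then the moments of
$ab$ determine its spectral distribution. Its Lebesgue decomposition is
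then known \cite{J21,AHK25}, following the model of Belinschi's theorem
for selfadjoint sums \cite{B08}. Without positivity the moments may say
very little: for two free centred semicircular elements, all the
moments of the product vanish. What one wants to know in general is the
{\em Brown measure} \cite{B86}, which plays the role of the eigenvalue
distribution for a non-normal operator.

Brown measures of free products and sums have been found in a series of
cases where at least one operator is of a special kind. These include
$R$-diagonal elements \cite{HL00,BL01,BZ22}, circular and elliptic
elements \cite{HZ23,BYZ24}, and free multiplicative Brownian motion
\cite{DHK22,HZ23}. For $x+iy$ with $x,y$ free and selfadjoint there are
results when $y$ is semicircular \cite{HH22}, when $y$ is free Poisson
\cite{LNSZ25}, and when both spectra have two points \cite{Z24}.
Absolute continuity for polynomials in circular elements was proved
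recently in \cite{CKMYZ26}. For general operators, $2\times2$
subordination computes a regularized Brown measure \cite{BSS18}, and
equations for the unregularized one have been derived non-rigorously in
physics \cite{JN06,BJN11,FR22}. To our knowledge there has been no
counterpart of Belinschi's theorem, even for $x+iy$ or for $xy$.

We prove such a theorem for all pairs of bounded $*$-free operators. To
an operator $a$ we attach the function
\[
K_a(m)=\max\bigl\{\,\tau\log(h_{11}+h_{12}a+h_{21}a^*+h_{22}a^*a)
\ \mid\ h\geq0,\ \tr(hm)=1\,\bigr\}
\]
of a positive definite $2\times2$ matrix $m$. Our first result, Theorem
\ref{thm:det}, says that for $*$-free non-scalar $a,b$ the
Fuglede--Kadison determinant $\Delta$ satisfies
\begin{equation}\label{eq:intro}
2\log\Delta(a-b)=\inf_{\det m=1}\bigl(K_a(m)+K_b(m)\bigr).
\end{equation}
A linear change of variable in $K_b$ gives in the same way
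$\Delta(a+b-z)$ and $\Delta(ab-z)$. When the maximizing matrices $h$
have rank one, the optimality conditions for the product reduce to the
relation $S_{ab}=S_aS_b$. The planar part of the Brown measure lives
where they have rank two.

The main result is Theorem \ref{thm:main}. It says that the Brown
measure of $ab$, and likewise that of $a+b$, is the sum of three parts.

$\bullet$ An atomic part, carried by a finite set which is read off
from the eigenvalues of $a$ and $b$.

$\bullet$ A part which has a density with respect to arc length on an
explicit curve. The curve is empty unless $a$ and $b$ are both normal,
each with spectrum on a line or on a circle.

$\bullet$ A part which has a real-analytic density on an open subset of
$\bC$. This density is locally bounded away from the finite set and the
curve. It is strictly positive, unless $a$ and $b$ both satisfy
quadratic equations.

\noindent
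We also find that these Brown measures depend continuously on the
$*$-distributions of $a$ and $b$ (Corollary \ref{cor:cont}), although
the Brown measures of $a$ and $b$ themselves do not.

Some ingredients have precedents. The passage to $2\times2$ matrices is
the standard one from \cite{BSS18}. Determinant formulas like the one
in Lemma \ref{lem:bethe} appear in \cite{BZ22} when one summand is
$R$-diagonal. Mai and Speicher \cite{MS24} expressed the determinant of
a matrix-valued semicircular element as an infimum over positive
matrices, and the convexity used in Lemma \ref{lem:convex} is of the
type introduced by Kempf and Ness \cite{KN79}.

The rest of the paper is divided into four sections. Section 2 collects
the background. Section 3 proves the determinant formula, and Section 4
derives the Lebesgue decomposition from it. Section 5 explains the
relation with the reciprocal $S$-transform, and works out $xy$ and
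$x+iy$.

\newsec{Background and notations}

\begin{center}
{\bf 2A. Determinants and Brown measure}
\end{center}

\noindent
Throughout, $\cA$ is a von Neumann algebra with a faithful normal
tracial state $\tau$. We write $\tr$ for the unnormalized trace on
$M_2(\bC)$, and $E=\mathrm{id}\otimes\tau:M_2(\cA)\to M_2(\bC)$. The
positive definite and the positive semidefinite matrices in $M_2(\bC)$
form the sets $\cP$ and $\cPb$. For an element or a column $C$ we put
$|C|^2=C^*C$ and $\|C\|_2^2=\tau(C^*C)$. We abbreviate $(g^*)^{-1}$ to
$g^{-*}$, and use $\partial,\bar\partial$ for the Wirtinger derivatives.

\begin{review}\label{rev:det}
For the first two items see \cite{B86,HS07}.

$1^o$ The Fuglede--Kadison determinant of $x\in\cA$ is
$\Delta(x)=\exp\tau(\log|x|)$. The Brown measure $\mu_x$ is the
probability measure, supported in the spectrum $\sigma(x)$, for which
\[
\Phi(z):=2\log\Delta(x-z)=\int\log|\zeta-z|^2\,d\mu_x(\zeta),
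\qquad z\in\bC.
\]
Thus $\mu_x=\frac1\pi\bar\partial\partial\Phi$. If $\Phi_r(z)$ is the
mean of $\Phi$ over the circle of radius $r$ around $z$, then
$\mu_x(\{z\})=\lim_{r\to0}\Phi_r(z)/(2\log r)$. When $\Phi(z)$ is
finite, one has Jensen's formula
\begin{equation}\label{eq:jensen}
\Phi_r(z)-\Phi(z)=2\int_0^r\mu_x(\{|\zeta-z|\leq s\})\,\frac{ds}{s}.
\end{equation}

$2^o$ $\Delta$ is multiplicative on the algebra of affiliated operators
$x$ with $\tau(\log^+|x|)<\infty$. This algebra contains $p^{-1}$
whenever $p\in\cA$ and $\Delta(p)>0$. We denote by $\nul(x)$ the trace
of the projection onto $\ker x$. One has $\nul(x-z)\leq\mu_x(\{z\})$.

$3^o$ On positive elements $\tau\log$ is increasing, and
$\tau\log x=\inf_{\delta>0}\tau\log(x+\delta)$ is upper semicontinuous.
If $0\leq x,y\leq L$, then
\begin{equation}\label{eq:strong}
\tau\log\frac{x+y}{2}\ \geq\ \frac{\tau\log x+\tau\log y}{2}
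+\frac{\|x-y\|_2^2}{8L^2}.
\end{equation}
Indeed, for invertible $x,y$ the second derivative of $\tau\log$ along
$x_t=x+t(y-x)$ is $-\|x_t^{-1/2}(y-x)x_t^{-1/2}\|_2^2$. The general
case follows by adding $\delta$ and letting $\delta\to0$.

$4^o$ Let $C(\zeta)$ be a column over $\cA$ which is holomorphic in
$\zeta$, with $C^*C$ invertible, and let $P=C(C^*C)^{-1}C^*$.
Differentiating twice gives
\begin{equation}\label{eq:levi}
\bar\partial\partial\,\tau\log(C^*C)
=\|(1-P)\,C'\,(C^*C)^{-1/2}\|_2^2\ \geq0,
\end{equation}
with equality if and only if $C'\in C\cA$.
\end{review}

\begin{center}
{\bf 2B. Subordination over \boldmath{$M_2(\bC)$}}
\end{center}

\noindent
For selfadjoint $X\in M_2(\cA)$, and $\beta\in M_2(\bC)$ with
$\im\beta>0$, put $G_X(\beta)=E((\beta-X)^{-1})$ and
$H_X(\beta)=G_X(\beta)^{-1}-\beta$. Freeness will enter only through
the next result, which is a case of Theorem 2.2 in \cite{BMS17}.

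\begin{proposition}\label{prop:sub}
Let $X,Y\in M_2(\cA)$ be selfadjoint, with the entries of $X$ free from
those of $Y$. There are analytic self-maps $\omega_1,\omega_2$ of
$\{\im\beta>0\}$ such that $\im\omega_j(\beta)\geq\im\beta$ and
\[
G_{X+Y}(\beta)=G_X(\omega_1(\beta))=G_Y(\omega_2(\beta))
=\bigl(\omega_1(\beta)+\omega_2(\beta)-\beta\bigr)^{-1}.
\]
Moreover, $\omega_1(\beta)$ is the limit of the iterates of
$\omega\mapsto H_Y(H_X(\omega)+\beta)+\beta$, started at $\beta$.
\end{proposition}

We need it in integrated form. For $a\in\cA$, $w\in\bC$ and $t>0$ put
$L_a(w,t)=\tau\log(|a-w|^2+t^2)$.

\begin{lemma}\label{lem:bethe}
Let $a,b\in\cA$ be $*$-free and let $\ee>0$. The function
\[
W_\ee=L_a(w_1,v_1+\ee)+L_b(w_2,v_2+\ee)
-\log\bigl(|w_1-w_2|^2+(v_1+v_2)^2\bigr)
\]
of $w_1,w_2\in\bC$ and $v_1,v_2>0$ has a critical point at which its
value is $L_{a-b}(0,2\ee)$.
\end{lemma}

\begin{proof}
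Put
\[
X=\begin{pmatrix}0&a\\a^*&0\end{pmatrix},\qquad
Y=-\begin{pmatrix}0&b\\b^*&0\end{pmatrix},\qquad
q(w,t)=\begin{pmatrix}it&w\\ \bar w&it\end{pmatrix}.
\]
Direct computation gives
\begin{equation}\label{eq:quat}
q(w,t)^{-1}=\frac{q(w,-t)}{|w|^2+t^2},\qquad
G_X(q(w,t))=q\bigl(\partial_{\bar w}L_a,-\tfrac12\partial_tL_a\bigr).
\end{equation}
So for $\beta=q(0,2\ee)$ the iteration in Proposition \ref{prop:sub}
stays in the real vector space of the matrices $q(w,t)$. Hence
$\omega_1(\beta)=q(w_1,v_1+\ee)$ and $\omega_2(\beta)=q(-w_2,v_2+\ee)$,
where $v_j\geq\ee$ and $w_j,v_j$ depend smoothly on $\ee$. With
$D=|w_1-w_2|^2+(v_1+v_2)^2$, the subordination relations become
\[
\partial_{\bar w}L_a=-\partial_{\bar w}L_b=\frac{w_1-w_2}{D},\qquad
\partial_tL_a=\partial_tL_b=\frac{2(v_1+v_2)}{D}
=(\partial_tL_{a-b})(0,2\ee).
\]
They show that we have a critical point of $W_\ee$. The derivative in
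$\ee$ of the critical value is therefore $\partial_tL_a+\partial_tL_b$,
which is also the derivative of $L_{a-b}(0,2\ee)$.

It remains to compare the two functions as $\ee\to\infty$. Each
$q(w,t)$ is a multiple of a unitary, so the Neumann series shows that
$H_X$ and $H_Y$ are bounded on the matrices $q(w,t)$ with $t$ large.
Since $\omega_1=\beta+H_Y(\omega_2)$ and $\omega_2=\beta+H_X(\omega_1)$,
we get $w_j=O(1)$ and $v_j=\ee+O(1)$. Both functions are thus
$2\log(2\ee)+o(1)$.
\end{proof}

\newsec{The determinant formula}

\noindent
The goal of this section is Theorem \ref{thm:det}. In order to treat
products and sums together, we replace operators by columns with two
entries.

\begin{definition}\label{def:K}
A column $A=(a_1,a_2)^t$ over $\cA$ is {\em admissible} if $A^*A$ is
invertible and $a_1,a_2$ are linearly independent. For such a column,
$h\in\cPb$ and $m\in\cP$, we put
\[
f_A(h)=\tau\log(A^*hA),\qquad
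K_A(m)=\max\{f_A(h)\mid h\in\cPb,\ \tr(hm)=1\}.
\]
A matrix $h$ which attains the maximum is called {\em optimal} for
$(A,m)$.
\end{definition}

The column $(1,a)^t$ is admissible when $a$ is not a scalar, and gives
the function $K_a$ from the introduction.

\begin{remark}\label{rem:K}
$1^o$ The function $f_A$ is concave, increasing and upper
semicontinuous on $\cPb$, is real-analytic on $\cP$, and satisfies
$f_A(\lambda h)=f_A(h)+\log\lambda$. So the maximum exists, is finite,
and
\begin{equation}\label{eq:legendre}
K_A(m)=\sup_{h\in\cP}\bigl(f_A(h)-\log\tr(hm)\bigr)
=1+\max_{h\in\cPb}\bigl(f_A(h)-\tr(hm)\bigr).
\end{equation}
In particular $|K_A(m)-K_A(m')|\leq s$ if $e^{-s}m\leq m'\leq e^sm$.

$2^o$ By concavity and homogeneity, a matrix $h\in\cP$ is optimal for
$(A,m)$ if and only if $\nabla f_A(h)=m$. Here the gradient refers to
the pairing $\tr(hm)$.

$3^o$ Explicitly, $\nabla f_A(h)=E\bigl(A(A^*hA)^{-1}A^*\bigr)$.

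$4^o$ For invertible $g\in M_2(\bC)$ one has $K_{gA}(gmg^*)=K_A(m)$,
and $h$ is optimal for $(gA,gmg^*)$ if and only if $g^*hg$ is optimal
for $(A,m)$. We refer to this as {\em covariance}.
\end{remark}

\begin{theorem}\label{thm:det}
Let $A=(1,a)^t$ and $B=(b_1,b_2)^t$ be admissible, with $a$ $*$-free
from $\{b_1,b_2\}$. Then
\begin{equation}\label{eq:det}
2\log\Delta(ab_1-b_2)
=\inf_{m\in\cP}\bigl(K_A(m)+K_B(m)+\log\det m\bigr).
\end{equation}
\end{theorem}

The expression to be minimized does not change when $m$ is rescaled, so
one may require $\det m=1$. For columns of scalars, the same definition
gives $K_A(m)=\log(A^*m^{-1}A)$, and (\ref{eq:det}) becomes Hadamard's
inequality, optimized over the inner products on $\bC^2$. The proof of
the theorem uses a regularization and two lemmas.

\begin{notation}
For $\ee\geq0$ put
\[
f_A^\ee(h)=\tau\log\Bigl(A^*hA+
\bigl(2\ee\sqrt{\det h}+\ee^2h_{22}\bigr)a_1^*a_1\Bigr).
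\]
We define $K_A^\ee$ and its optimal matrices from $f_A^\ee$, as in
Definition \ref{def:K}, and put
$J^\ee_{A,B}=K_A^\ee+K_B^\ee+\log\det$. Since $\sqrt{\det}$ is concave,
increasing and homogeneous of degree one on $\cPb$, parts $1^o$ and
$2^o$ of Remark \ref{rem:K} remain valid. The superscript is omitted
when $\ee=0$.
\end{notation}

\begin{lemma}\label{lem:convex}
Let $A,B$ be admissible and let $\ee\geq0$. Suppose that $h_1$ and
$h_2$ are optimal for $K_A^\ee(m)$ and $K_B^\ee(m)$ respectively, and
that $h_1+h_2=m^{-1}$. Then $m$ minimizes $J^\ee_{A,B}$.
\end{lemma}

\begin{proof}
Every element of $\cP$ is proportional to a point on a curve
$m_s=m^{1/2}e^{sH}m^{1/2}$, with $H=H^*$ and $\tr H=0$. We first show
that $K_A^\ee(m_s)$ is convex in $s$. For $\zeta\in\bC$ put
$\gamma=e^{-\zeta H/2}m^{-1/2}$. Then $\gamma\,m_{\re\zeta}\,\gamma^*=1$,
so
\[
K_A^\ee(m_{\re\zeta})
=\sup\{f_A^\ee(\gamma^*h\gamma)\mid h\in\cP,\ \tr h=1\}.
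\]
The number $d=\det(\gamma^*h\gamma)$ does not depend on $\zeta$. Hence
$f_A^\ee(\gamma^*h\gamma)=\tau\log(C^*C)$ for the holomorphic column
$C$ obtained by stacking $h^{1/2}\gamma A$, $(2\ee\sqrt d)^{1/2}a_1$
and $\ee h^{1/2}\gamma\,(0,a_1)^t$. By (\ref{eq:levi}) this is
subharmonic in $\zeta$. The supremum is continuous, so it is
subharmonic too. Since it depends only on $\re\zeta$, it is convex.

The same holds for $B$, so $J^\ee_{A,B}(m_s)$ is convex. It is bounded
below by
\[
f_A^\ee(h_1)+f_B^\ee(h_2)-\log\tr(h_1m_s)-\log\tr(h_2m_s)+\log\det m,
\]
with equality at $s=0$. The derivative of this lower bound at $0$ is
$-\tr H=0$. So $s=0$ is a point of minimum.
\end{proof}

For admissible columns, possibly over different algebras, we write
$A_n\to A$ if the entries converge in joint $*$-distribution and there
is $\delta_0>0$ with $\delta_0\leq A_n^*A_n\leq1/\delta_0$ for all $n$.

\begin{lemma}\label{lem:cont}
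Suppose that $A_n\to A$.

$1^o$ If $\ee_n\to\ee$, then $K_{A_n}^{\ee_n}\to K_A^\ee$ locally
uniformly on $\cP$.

$2^o$ Let $\det m_n=1$ and $R_n=\|m_n\|\to\infty$. Let $\xi_n$ be a
unit eigenvector of $m_n$ for the eigenvalue $1/R_n$, and suppose that
$\xi_n\to\xi$. Then
\[
\liminf_n\ K_{A_n}(m_n)/\log R_n\ \geq\ 1-2\nul(\xi^*A).
\]
\end{lemma}

\begin{proof}
$1^o$ Approximating $\log$ by polynomials shows that
$f_{A_n}^{\ee_n}\to f_A^\ee$ uniformly on compact subsets of $\cP$. By
(\ref{eq:legendre}), $\liminf K_{A_n}^{\ee_n}(m)\geq K_A^\ee(m)$. For
$\delta>0$, the inequality
$f_{A_n}^{\ee_n}(h)\leq f_{A_n}^{\ee_n}(h+\delta)$ gives
$\limsup K_{A_n}^{\ee_n}(m)\leq K_A^\ee(m)+\log(1+\delta\tr m)$. So we
have pointwise convergence, and the functions are equicontinuous by
Remark \ref{rem:K}.1.

$2^o$ The matrix $h=R_n\xi_n\xi_n^*+R_n^{-1}$ satisfies
$\tr(hm_n)\leq3$ and $A_n^*hA_n\geq R_n|\xi_n^*A_n|^2+\delta_0/R_n$.
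Fix $\delta>0$, and let $p_n$ be the mass of $[0,\delta]$ for the
distribution of $|\xi_n^*A_n|^2$. Then
\[
K_{A_n}(m_n)\geq p_n\log(\delta_0/R_n)+(1-p_n)\log(\delta R_n)-\log3
=(1-2p_n)\log R_n+O(1).
\]
Now $\limsup p_n$ is at most the mass of $[0,\delta]$ for
$|\xi^*A|^2$, and this tends to $\nul(\xi^*A)$ as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
We will show that for every $\ee>0$
\begin{equation}\label{eq:reg}
\tau\log\bigl(|ab_1-b_2|^2+4\ee^2|b_1|^2\bigr)=\inf J^\ee_{A,B}.
\end{equation}
This suffices. As $\ee\downarrow0$ the left-hand side tends to
$2\log\Delta(ab_1-b_2)$, while $J^\ee_{A,B}$ decreases to $J_{A,B}$ by
Lemma \ref{lem:cont}.1, and the infima over $\ee$ and over $m$ commute.

{\em Case 1:} $B=(1,b)^t$. Write $h_1,h_2\in\cP$ in the form
\[
h_j=\lambda_j\begin{pmatrix}|w_j|^2+v_j^2&-\bar w_j\\-w_j&1\end{pmatrix},
\qquad \lambda_j,v_j>0,\ w_j\in\bC.
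\]
Then $f_A^\ee(h_1)=L_a(w_1,v_1+\ee)+\log\lambda_1$, and similarly for
$B$. The function $f_A^\ee(h_1)+f_B^\ee(h_2)-\log\det(h_1+h_2)$ equals
\[
L_a(w_1,v_1+\ee)+L_b(w_2,v_2+\ee)-\log\Bigl(|w_1-w_2|^2
+\bigl(1+\tfrac{\lambda_1}{\lambda_2}\bigr)v_1^2
+\bigl(1+\tfrac{\lambda_2}{\lambda_1}\bigr)v_2^2\Bigr).
\]
For $\lambda_j=1/v_j$ its derivatives in $\lambda_1,\lambda_2$ vanish
and it reduces to $W_\ee$. By Lemma \ref{lem:bethe} it therefore has a
critical point $(h_1,h_2)$ with value $L_{a-b}(0,2\ee)$. Put
$m=(h_1+h_2)^{-1}$. Criticality means that
$\nabla f_A^\ee(h_1)=\nabla f_B^\ee(h_2)=m$. So $h_1,h_2$ are optimal,
and the critical value is $J^\ee_{A,B}(m)$. By Lemma \ref{lem:convex}
this is the infimum.

{\em Case 2:} $b_1$ is invertible. Then $B=(1,b)^tb_1$ with
$b=b_2b_1^{-1}$. Passing from $(1,b)^t$ to $B$ adds $2\log\Delta(b_1)$
to both sides of (\ref{eq:reg}).

{\em Case 3:} $B$ is arbitrary. Write $b_1=u|b_1|$ with $u$ a unitary
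in $W^*(b_1)$, and apply Case 2 to $B_n=(u(|b_1|+\frac1n),b_2)^t$, which
is admissible for large $n$. The left-hand sides of (\ref{eq:reg})
converge, since $|ab_1-b_2|^2+4\ee^2|b_1|^2$ dominates a positive
multiple of $B^*B$.

On the right, $J^\ee_{A,B_n}\to J^\ee_{A,B}$ locally uniformly. There
is $\delta>0$ such that $A^*hA+\ee^2h_{22}\geq\delta\tr h$ on $\cPb$,
as one checks on matrices of rank one. Hence
$K_A^\ee(m)\geq\log(\delta\|m\|)$ when $\det m=1$. We also have
$K^\ee_{B_n}\geq K_{B_n}$, and $\nul(\xi^*B)<1$ for every $\xi\neq0$.
By Lemma \ref{lem:cont}.2, $J^\ee_{A,B_n}(m_n)\to\infty$ along any
subsequence with $\det m_n=1$ and $\|m_n\|\to\infty$. So the infima
converge as well.
\end{proof}

\newsec{The Lebesgue decomposition of the Brown measure}

\noindent
In this section $a,b\in\cA$ are $*$-free, and neither is a scalar. The
symbol $\circ$ stands for either addition or multiplication, and
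$\Phi(z)=2\log\Delta(a\circ b-z)$.

\begin{notation}\label{not:main}
$1^o$ Let $F$ be the set of numbers $\alpha\circ\beta$ such that
$\nul(a-\alpha)+\nul(b-\beta)\geq1$. For the product we also include
$0$ in $F$.

$2^o$ If $a$ and $b$ are both normal, let $\Gamma$ be the set of $z$
such that $\sigma(a)$ and $z-\sigma(b)$ lie on one circle of the
Riemann sphere. For the product, take $z\neq0$ and use $z/\sigma(b)$ in
place of $z-\sigma(b)$. If $a$ or $b$ is not normal, let
$\Gamma=\emptyset$. Put $U=\bC\setminus(F\cup\Gamma)$.

$3^o$ Put $A=(1,a)^t$, $B=(1,b)^t$, $B_z=g_zB$ and
$\theta_z=(\partial g_z)g_z^{-1}$, where
\[
\begin{array}{llll}
\mbox{for the sum:}
&g_z=\begin{pmatrix}1&0\\z&-1\end{pmatrix},
&B_z=\begin{pmatrix}1\\z-b\end{pmatrix},
&\theta_z=\begin{pmatrix}0&0\\1&0\end{pmatrix};\\[14pt]
\mbox{for the product:}
&g_z=\begin{pmatrix}0&1\\z&0\end{pmatrix},
&B_z=\begin{pmatrix}b\\z\end{pmatrix},
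&\theta_z=\begin{pmatrix}0&0\\0&1/z\end{pmatrix}.
\end{array}
\]

$4^o$ Let $\Omega$ be the set of $z\in U$ for which there are
$h_1,h_2\in\cP$ with
\begin{equation}\label{eq:system}
E\bigl(A(A^*h_1A)^{-1}A^*\bigr)
=E\bigl(B_z(B_z^*h_2B_z)^{-1}B_z^*\bigr)=(h_1+h_2)^{-1}.
\end{equation}
\end{notation}

\begin{remark}\label{rem:sets}
$1^o$ The set $F$ is finite. Indeed, the numbers $\nul(a-\alpha)$ have
sum at most $1$ and maximum less than $1$, and the same holds for $b$.
Writing $\xi^*$ as a multiple of $(-\alpha,1)$ or of $(1,0)$, we see
that for $z\notin F$
\begin{equation}\label{eq:stable}
\nul(\xi^*A)+\nul(\xi^*B_z)<1,\qquad 0\neq\xi\in\bC^2.
\end{equation}

$2^o$ For an admissible column $C$, let $Z_C$ be the real vector space
of selfadjoint $k\in M_2(\bC)$ with $C^*kC=0$. If $0\neq k\in Z_A$,
then either $|a-w|$ is a scalar for some $w$, or $\re(wa)$ is a scalar
for some $w\neq0$. Since $\cA$ is finite, $a$ is then normal, and its
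spectrum lies on the circle of the Riemann sphere defined by $k$.
Applying this also to $b$ and $g_z^*kg_z$, we find that for $z\notin F$
\begin{equation}\label{eq:transv}
z\in U\quad\Longleftrightarrow\quad Z_A\cap Z_{B_z}=\{0\}.
\end{equation}
In particular $U$ is open.

$3^o$ Take $\alpha_1\neq\alpha_2$ in $\sigma(a)$ and
$\beta_1\neq\beta_2$ in $\sigma(b)$, assuming $\Gamma\neq\emptyset$.
Four points on a circle have real cross-ratio, so
\[
\frac{(z-\alpha_1\circ\beta_1)(z-\alpha_2\circ\beta_2)}
{(\alpha_1-\alpha_2)(\beta_1-\beta_2)\det g_z}\in\bR,\qquad z\in\Gamma.
\]
This rational function of $z$ is not constant. Hence $\Gamma$ lies on a
real algebraic curve.

$4^o$ Usually $\Gamma$ is finite. If $\sigma(a)$ has at least three
points, then it lies on at most one circle $\Sigma$, and
$\Gamma\subseteq\Sigma\circ\beta$ for all $\beta\in\sigma(b)$ (with
$\beta\neq0$ for the product). Two distinct circles share at most two
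points, and the roles of $a$ and $b$ can be exchanged. So if $\Gamma$
is infinite and the spectra do not both have two points, then for the
sum they lie on parallel lines. For the product, both lie on lines
through $0$, or both lie on circles centred at $0$, or one operator is
a multiple of a projection and the other has spectrum on a line.
\end{remark}

\begin{theorem}\label{thm:main}
Let $a,b$ be $*$-free non-scalar elements of $\cA$, and let $\mu$ be
the Brown measure of $a+b$ or of $ab$. Let $F,\Gamma,U,\Omega$ be as in
Notation \ref{not:main}.

$1^o$ All atoms of $\mu$ lie in the finite set $F$. On
$\Gamma\setminus F$, the measure $\mu$ has a locally bounded density
with respect to arc length.

$2^o$ On $U$, the measure $\mu$ has a locally bounded density with
respect to area. This density vanishes almost everywhere on
$U\setminus\Omega$.

$3^o$ The set $\Omega$ is open. For $z\in\Omega$, the number
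\begin{equation}\label{eq:G}
G(z)=\tr\bigl(h_2\,\theta_z\,(h_1+h_2)^{-1}\bigr)
\end{equation}
does not depend on the solution of (\ref{eq:system}). The function $G$
is real-analytic on $\Omega$, and the density of $\mu$ there is
$\frac1\pi\bar\partial G$.

$4^o$ If at least one of $a,b$ is not a root of a quadratic polynomial,
then the density is strictly positive on $\Omega$.
\end{theorem}

The proof takes five lemmas. Write $J_z=J_{A,B_z}$. By Theorem
\ref{thm:det} and covariance, whenever $g_z$ is invertible we have
\begin{equation}\label{eq:Phi}
\Phi(z)=\inf J_z,\qquad
J_z(m)=K_A(m)+K_B(g_z^{-1}mg_z^{-*})+\log\det m.
\end{equation}
By a {\em solution at $z$} we will mean a triple $(m,h_1,h_2)$ such
that $h_1$ is optimal for $(A,m)$, $h_2$ is optimal for $(B_z,m)$, and
$h_1+h_2=m^{-1}$. Solutions can be rescaled, and by Lemma
\ref{lem:convex} each of them has $J_z(m)=\Phi(z)$.

The two matrices $m^{1/2}h_jm^{1/2}$ have trace $1$ and add up to the
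identity. So either both $h_j$ have rank one, or both are invertible.
By Remark \ref{rem:K}, the solutions of the second kind are exactly
those given by (\ref{eq:system}).

\begin{lemma}\label{lem:exist}
There is a solution at every $z\notin F$. When $z$ ranges over a
compact subset of $\bC\setminus F$, the quadruples $(z,m,h_1,h_2)$
given by solutions with $\det m=1$ form a compact set. The function
$\Phi$ is locally Lipschitz on $\bC\setminus F$.
\end{lemma}

\begin{proof}
Suppose that $z_n\to z\notin F$, $\det m_n=1$ and $\|m_n\|\to\infty$.
Then $J_{z_n}(m_n)\to\infty$, by Lemma \ref{lem:cont}.2 and
(\ref{eq:stable}). So minimizers of $J_z$ with determinant $1$ exist,
and stay in a compact subset of $\cP$ locally in $z$. The Lipschitz
property now follows from (\ref{eq:Phi}) and Remark \ref{rem:K}.1.
Limits of solutions are solutions, because $K$ is continuous and $f$ is
upper semicontinuous. This gives the compactness.

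By (\ref{eq:legendre}), $K_A$ and $K_{B_z}$ are convex on $\cP$ in the
ordinary sense, and their subgradients are the negatives of the optimal
matrices \cite[Theorem 23.5]{R70}. If $m$ minimizes $J_z$, then
$-m^{-1}$ is a subgradient of $K_A+K_{B_z}$ at $m$. It is the sum of a
subgradient of $K_A$ and one of $K_{B_z}$ \cite[Theorem 23.8]{R70}, and
this produces a solution.
\end{proof}

\begin{lemma}\label{lem:upper}
Let $C$ be admissible, and let $h$ be optimal for $(C,m)$. For all
small selfadjoint matrices $\delta$ orthogonal to $Z_C$,
\[
K_C(m+\delta)\leq K_C(m)-\tr(h\delta)+O(\|\delta\|^2).
\]
The estimate is uniform for $m$ in a compact subset of $\cP$.
\end{lemma}

\begin{proof}
Let $h'\in\cPb$ with $\tr(h'm)=1$, and put $d=\|C^*(h'-h)C\|_2$. Since
$f_C(\frac{h+h'}2)\leq f_C(h)$, inequality (\ref{eq:strong}) gives
$f_C(h')\leq K_C(m)-c_1d^2$ with $c_1>0$. The map
$k\mapsto\|C^*kC\|_2$ is a norm on the selfadjoint matrices modulo
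$Z_C$, so $|\tr((h'-h)\delta)|\leq c_2d\|\delta\|$. Therefore
\[
f_C(h')-\log\bigl(1+\tr(h'\delta)\bigr)
\leq K_C(m)-\tr(h\delta)+\bigl(c_2d\|\delta\|-c_1d^2\bigr)
+O(\|\delta\|^2).
\]
The bracket is at most $c_2^2\|\delta\|^2/(4c_1)$, and the supremum of
the left-hand side over $h'$ is $K_C(m+\delta)$.
\end{proof}

\begin{lemma}\label{lem:C11}
On $U$ the function $\Phi$ has a locally Lipschitz gradient. For every
solution at $z\in U$ one has $\partial\Phi(z)=\tr(h_2\theta_zm)$.
\end{lemma}

\begin{proof}
Fix bases of $Z_A$ and $Z_B$. Let $\Lambda_z$ be the linear map which
sends a selfadjoint matrix $m'$ to the list of the numbers $\tr(km')$,
for $k$ in the first basis, and $\tr(kg_z^{-1}m'g_z^{-*})$, for $k$ in
the second. Since $g_z^{-*}Z_Bg_z^{-1}=Z_{B_z}$, relation
(\ref{eq:transv}) says that $\Lambda_z$ is onto for $z\in U$.

Take a solution at $z\in U$ with $\det m=1$. For $z'$ near $z$ put
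\[
m(z')=m+\Lambda_{z'}^*(\Lambda_{z'}\Lambda_{z'}^*)^{-1}
(\Lambda_zm-\Lambda_{z'}m),
\]
which is read as $m$ if both bases are empty. This is smooth in $z'$,
with $m(z)=m$ and $\Lambda_{z'}m(z')=\Lambda_zm$. So the increments
\[
\delta=m(z')-m,\qquad
\delta'=g_{z'}^{-1}m(z')g_{z'}^{-*}-g_z^{-1}mg_z^{-*}
\]
are orthogonal to $Z_A$ and to $Z_B$ respectively. With $\zeta=z'-z$ we
have
\[
g_z\delta'g_z^*=\delta-\zeta\theta_zm-\bar\zeta m\theta_z^*+O(|\zeta|^2).
\]
Now use $\Phi(z')\leq J_{z'}(m(z'))$, and apply Lemma \ref{lem:upper}
to $K_A$ and to $K_B$, with the optimal matrices $h_1$ and
$g_z^*h_2g_z$. The terms linear in $\delta$ cancel against the one from
$\log\det$, because $h_1+h_2=m^{-1}$. We are left with
\begin{equation}\label{eq:barrier}
\Phi(z+\zeta)\leq\Phi(z)+2\re\bigl(\zeta\tr(h_2\theta_zm)\bigr)
+c\,|\zeta|^2,\qquad |\zeta|\leq r.
\end{equation}
By Lemma \ref{lem:exist}, $c$ and $r$ can be chosen uniformly for $z$
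in a compact subset of $U$.

Thus $\Phi(z)-c|z|^2$ is locally concave. So the second derivative of
$\Phi$ in any unit direction is at most $2c$, in the sense of
distributions. As $\Phi$ is subharmonic, the second derivative in the
perpendicular direction is at least $-2c$. Hence all second derivatives
are locally bounded, and (\ref{eq:barrier}) identifies the gradient.
\end{proof}

\begin{lemma}\label{lem:inner}
The set $\Omega$ is open. Near each of its points, (\ref{eq:system})
has a solution which is real-analytic in $z$.
\end{lemma}

\begin{proof}
The system describes the critical points of the real-analytic function
\[
f_A(h_1)+f_{B_z}(h_2)-\log\det(h_1+h_2)
\]
on $\cP\times\cP$. This function is invariant under joint rescaling of
$h_1,h_2$. We will show that the kernel of its Hessian at a critical
point is spanned by $(h_1,h_2)$. The lemma then follows from the
implicit function theorem on a hyperplane $\tr(h_1+h_2)=$ constant.

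Multiplying both columns on the left by $m^{-1/2}$ preserves
(\ref{eq:stable}) and the condition $Z_A\cap Z_{B_z}=\{0\}$. So by
covariance we may assume that $m=1$. Put
\[
V_1=A(A^*h_1A)^{-1/2},\qquad V_2=B_z(B_z^*h_2B_z)^{-1/2}.
\]
Then $V_j^*h_jV_j=1$ and $E(V_jV_j^*)=1$. Let $(\delta_1,\delta_2)$ be
in the kernel, and put $\delta=\delta_1+\delta_2$ and
$Y_j=V_j^*\delta_jV_j$. Linearizing (\ref{eq:system}) gives
$E(V_jY_jV_j^*)=\delta$ for $j=1,2$. In particular
$\tau(Y_j^2)=\tr(\delta_j\delta)$. Expanding the square, we get
\[
\|h_j^{1/2}(V_jY_j-\delta V_j)\|_2^2
=\tau(Y_j^2)-\tr(h_j\delta^2)=\tr(\delta_j\delta)-\tr(h_j\delta^2).
\]
The sum of the right-hand sides over $j$ is $0$. Hence
$V_jY_j=\delta V_j$.

Suppose that $\delta$ has eigenvectors $\xi,\xi'$ with eigenvalues
$d\neq d'$. Then $(\xi^*V_j)Y_j=d\,\xi^*V_j$, and similarly for $\xi'$.
So the right supports of $\xi^*V_j$ and $\xi'^*V_j$ lie under
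orthogonal spectral projections of $Y_j$. It follows that
$\nul(\xi^*A)+\nul(\xi'^*A)\geq1$, and likewise for $B_z$. This
contradicts (\ref{eq:stable}) for one of $\xi,\xi'$.

So $\delta$ is a scalar $d$, and then $Y_1=Y_2=d$. The matrix
$\delta_1-dh_1=-(\delta_2-dh_2)$ therefore lies in
$Z_A\cap Z_{B_z}=\{0\}$.
\end{proof}

\begin{lemma}\label{lem:outer}
One has $\bar\partial\partial\Phi=0$ almost everywhere on
$U\setminus\Omega$.
\end{lemma}

\begin{proof}
{\em Step 1: the equations at one point.} A solution at
$z\in U\setminus\Omega$ has $h_j=\xi_j\xi_j^*$. Let $\gamma$ be the
matrix with rows $\xi_1^*,\xi_2^*$, so that $\gamma^*\gamma=m^{-1}$.
Lemma \ref{lem:C11} gives
\begin{equation}\label{eq:Gouter}
\partial\Phi(z)=(\gamma\theta_z\gamma^{-1})_{22}.
\end{equation}
Write $\gamma A=(p,q)^t$ and $\gamma B_z=(q',p')^t$. By covariance, the
matrix units $e_{11}$ and $e_{22}$ are optimal for $(\gamma A,1)$ and
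$(\gamma B_z,1)$ respectively. In particular $\Delta(p),\Delta(p')>0$,
and we can form the affiliated operators $y=qp^{-1}$ and
$y'=q'p'^{-1}$. We claim that
\begin{equation}\label{eq:outer}
\|y\|_2\leq1,\qquad\|y'\|_2\leq1,\qquad\tau(y)=\tau(y')=0.
\end{equation}
Put $Y=(1,y)^t$, and take $k\in\cPb$ with $\tr k=1$. Comparing $e_{11}$
with $(1-t)e_{11}+tk$, and using the multiplicativity of $\Delta$, we
get $\tau\log(1+t(Y^*kY-1))\leq0$ for $0<t<1$. Divide by $t$ and let
$t\downarrow0$. Monotone convergence gives $\tau(Y^*kY)\leq1$. The
choice $k=e_{22}$ shows that $\|y\|_2\leq1$, and general $k$ shows that
$E(YY^*)\leq1$. The upper left entry of $E(YY^*)$ is $1$, so its
off-diagonal entry $\tau(y)$ vanishes. The proof for $y'$ is the same.

Put $\kappa=\tau(y^2)$ and $\kappa'=\tau(y'^2)$. We next check that
$\kappa\kappa'\neq1$. Otherwise (\ref{eq:outer}) and the equality case
of the Cauchy--Schwarz inequality give $\kappa=e^{2i\phi}$ and
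$\kappa'=e^{-2i\phi}$, with $e^{-i\phi}y$ and $e^{i\phi}y'$
selfadjoint. Then $e^{-i\phi}p^*q$ and $e^{-i\phi}q'^*p'$ are
selfadjoint. So $ie^{-i\phi}e_{12}-ie^{i\phi}e_{21}$ belongs to
$Z_{\gamma A}\cap Z_{\gamma B_z}$, contrary to (\ref{eq:transv}).

{\em Step 2: comparison of nearby points.} By the compactness in Lemma
\ref{lem:exist}, we can choose solutions with $\det m=1$ in a Borel way
(take the lexicographically least one). By Lusin's theorem it is enough
to work on a compact set $O\subseteq U\setminus\Omega$ on which this
choice is continuous. Almost every $z\in O$ is a density point of $O$
at which the Lipschitz function $\partial\Phi$ is differentiable. Fix
such a $z$, and let $z_n=z+\zeta_n\in O$ with $0\neq\zeta_n\to0$.

The matrices $\gamma_n$ belonging to $z_n$ can be chosen to tend to
$\gamma$. Write
\[
\gamma_n=d_n\begin{pmatrix}1&s_n\\s_n'&1\end{pmatrix}\gamma,
\qquad d_n\mbox{ diagonal},\quad d_n\to1,\quad s_n,s_n'\to0.
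\]
By (\ref{eq:outer}) at $z_n$, the operators
$y_n=(s_n'p+q)(p+s_nq)^{-1}$ have trace $0$ and are bounded in $L^2$.
They satisfy $y_n+s_ny_ny=s_n'+y$. So $y_n\to y$ in $L^1$, hence weakly
in $L^2$. Taking traces, we get
\begin{equation}\label{eq:lin1}
s_n'=(\kappa+o(1))\,s_n.
\end{equation}
Put $\Theta=\gamma\theta_z\gamma^{-1}$. Since
$\gamma B_{z_n}=(1+\zeta_n\Theta)\gamma B_z$, we have
\[
\gamma_nB_{z_n}=d_n'\begin{pmatrix}1&s_n+\zeta_n\Theta_{12}+o(\zeta_n)\\
s_n'+\zeta_n\Theta_{21}+o(\zeta_n)&1\end{pmatrix}\gamma B_z
\]
with $d_n'$ diagonal and $d_n'\to1$. The same argument, applied to
$y'$, now gives
\begin{equation}\label{eq:lin2}
s_n+\zeta_n\Theta_{12}
=(\kappa'+o(1))(s_n'+\zeta_n\Theta_{21})+o(\zeta_n).
\end{equation}
As $\kappa\kappa'\neq1$, equations (\ref{eq:lin1}) and (\ref{eq:lin2})
show that $s_n/\zeta_n$ and $s_n'/\zeta_n$ have limits which do not
depend on the sequence. By (\ref{eq:Gouter}), $\partial\Phi(z_n)$ does
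not involve $d_n$ and is a holomorphic function of $(s_n,s_n',\zeta_n)$.
So $(\partial\Phi(z_n)-\partial\Phi(z))/\zeta_n$ also has a limit which
does not depend on the sequence. At a density point every limiting
direction of $\zeta_n$ occurs. Hence the differential of $\partial\Phi$
at $z$ is complex linear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:exist} and (\ref{eq:jensen}), discs of small radius
$r$ have measure $O(r)$, locally uniformly on $\bC\setminus F$. So
there $\mu$ is locally dominated by a multiple of one-dimensional
Hausdorff measure. Together with Remark \ref{rem:sets}.3, this proves
$1^o$. Part $2^o$ follows from Lemmas \ref{lem:C11} and
\ref{lem:outer}. Part $3^o$ follows from Lemmas \ref{lem:C11} and
\ref{lem:inner}, with $G=\partial\Phi$.

For $4^o$, fix $z_0\in\Omega$ and a real-analytic family of solutions
near $z_0$, with first component $m(z)$. Let $(m,h_1,h_2)$ be its value
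at $z_0$. Put
\[
\eta=-\partial m(z_0)\,m^{-1},\qquad
\gamma(z)=m^{-1/2}(1+(z-z_0)\eta),\qquad k_j=m^{1/2}h_jm^{1/2}.
\]
Then $N:=\gamma(z)m(z)\gamma(z)^*=1+O(|z-z_0|^2)$. We use the matrices
$\gamma^*k_j\gamma$ in (\ref{eq:legendre}) to bound $J_z(m(z))$ from
below:
\[
\Phi(z)\geq f_{\gamma A}(k_1)+f_{\gamma B_z}(k_2)-\log|\det\gamma|^2
+\log\frac{\det N}{\tr(k_1N)\tr(k_2N)},
\]
with equality at $z_0$. The last term is $O(|z-z_0|^4)$, because
$k_1+k_2=1$ and $\tr k_j=1$. The term before it is harmonic. So
$\bar\partial\partial\Phi(z_0)$ is at least the sum of two quantities
of the form (\ref{eq:levi}). If it vanishes, then
\[
\eta A\in A\cA\qquad\mbox{and}\qquad
(\eta+\theta_{z_0})B_{z_0}\in B_{z_0}\cA.
\]
The first relation says that
$\eta_{21}+\eta_{22}a=a(\eta_{11}+\eta_{12}a)$. If $a$ is not a root of
a quadratic polynomial, then $\eta$ is a scalar, and we get
$\theta_{z_0}B_{z_0}\in B_{z_0}\cA$. If $b$ is not, then in the same
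way $\eta+\theta_{z_0}$ is a scalar, and we get
$\theta_{z_0}A\in A\cA$. Both conclusions are false, by the formulas in
Notation \ref{not:main}.3 and because $a,b\neq0$.
\end{proof}

We record two more consequences of (\ref{eq:Phi}).

\begin{corollary}\label{cor:cont}
Let $a_n,b_n$ be $*$-free for every $n$, with uniformly bounded norms.
Suppose that $a_n\to a$ and $b_n\to b$ in $*$-distribution, where $a,b$
are $*$-free and non-scalar. Then $\mu_{a_n+b_n}\to\mu_{a+b}$ and
$\mu_{a_nb_n}\to\mu_{ab}$ weakly.
\end{corollary}

\begin{proof}
Fix $z\notin F$. By Lemma \ref{lem:cont} and (\ref{eq:stable}), the
functions $J_z$ of the pairs $(a_n,b_n)$ converge locally uniformly,
and their approximate minimizers of determinant $1$ stay bounded. So
the corresponding potentials $\Phi_n(z)$ tend to $\Phi(z)$. They are
potentials of probability measures on a fixed disc, hence bounded in
$L^2_{\mathrm{loc}}$. So they converge in $L^1_{\mathrm{loc}}$, and
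their Laplacians converge weakly.
\end{proof}

\begin{proposition}\label{prop:atoms}
Suppose in addition that $a$ and $b$ are normal. Then
$\mu_{ab}(\{0\})=\max(\nul(a),\nul(b))$. Every other point
$\alpha\circ\beta$ of $F$, with $\alpha,\beta$ as in Notation
\ref{not:main}.1, has mass $\nul(a-\alpha)+\nul(b-\beta)-1$.
\end{proposition}

\begin{proof}
The stated numbers are lower bounds for the corresponding nullities of
$a\circ b-z$, hence for the masses. For the upper bounds, let $\nu$ be
any coupling of $\mu_a$ and $\mu_b$. Taking $h=m^{-1}/2$ in both $K_A$
and $K_{B_z}$, and applying Hadamard's inequality under the integral,
we get
\[
\Phi(z)\geq\int\log|\alpha'\circ\beta'-z|^2\,d\nu(\alpha',\beta')-\log4.
\]
By Review \ref{rev:det}.1, $\mu(\{z\})\leq\nu(\{\alpha'\circ\beta'=z\})$.
For the first claim, choose $\nu$ so that one of the events
$\{\alpha'=0\}$, $\{\beta'=0\}$ contains the other. For the second,
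choose $\nu$ carried by $\{\alpha'=\alpha\}\cup\{\beta'=\beta\}$.
\end{proof}

For non-normal operators we locate the atoms but do not compute their
masses.

\newsec{Application to the reciprocal \boldmath{$S$}-transform and to
selfadjoint variables}

\noindent
Put $M_a(\zeta)=\tau(\zeta a(1-\zeta a)^{-1})$. The reciprocal
$S$-transform, whose coefficients are the subject of \cite{D07} and
\cite{N10}, is the function $T_a=1/S_a$ described by
\begin{equation}\label{eq:T}
T_a(u)=\frac{uw}{1+u}\quad\mbox{when}\quad u=M_a(1/w).
\end{equation}
For $\tau(a)\neq0$ and large $w$ this defines a power series in $u$. In
general we read (\ref{eq:T}) as a multivalued function.

\begin{remark}
Consider a solution of rank one for the product, and suppose that the
rows of $\gamma$ are proportional to $(-w_1,1)$ and $(-w_2,1)$, with
$w_1w_2\neq0$. The equations $\tau(y)=\tau(y')=0$ from (\ref{eq:outer})
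then say that
\[
M_a(1/w_1)=M_b(w_2/z)=u,\qquad\mbox{where }\ \frac{u}{1+u}=\frac{w_2}{w_1}.
\]
Thus $T_a(u)=w_2$ and $T_b(u)=z/w_1$. Equation (\ref{eq:Gouter}) gives
$z\,\partial\Phi(z)=1+u$, which for $z\notin\sigma(ab)$ means that
$M_{ab}(1/z)=u$. So $T_{ab}(u)=zw_2/w_1=T_a(u)T_b(u)$, and we recover
Voiculescu's formula. The system (\ref{eq:system}) is what replaces it
on $\Omega$.
\end{remark}

From now on $x,y$ denote free selfadjoint non-scalar elements of $\cA$.
We assume that at least one of them has three or more points in its
spectrum. (Otherwise $Z_A+Z_{B_z}$ contains all selfadjoint matrices
when $z\in U$. Since (\ref{eq:system}) makes $m$ orthogonal to this
sum, $\Omega$ is empty and the Brown measure lives on $F\cup\Gamma$.)
The next theorem shows that the non-real part of $\mu_{xy}$ is governed
by the non-real branches of $T_x$ and $T_y$ over $(-1,0)$.

\begin{theorem}\label{thm:xy}
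The part of $\mu_{xy}$ on $\bR$ consists of the atoms from Proposition
\ref{prop:atoms} and of a density which is locally bounded on
$\bR\setminus F$. The rest of $\mu_{xy}$ is carried by the open set
$\Omega$. A non-real number $z=\rho e^{i\phi}$ belongs to $\Omega$ if
and only if there are $u\in(0,1)$ and $w_1,w_2\neq0$, with arguments
$\phi_1,\phi_2\in(0,\pi)$, such that $M_x(1/w_1)=M_y(1/w_2)=-u$ and
\begin{equation}\label{eq:xy}
\rho=\frac{u\,|w_1w_2|}{1-u},\qquad
|\cos\phi+\cos\phi_1\cos\phi_2|<\sin\phi_1\sin\phi_2.
\end{equation}
The number $u$ is determined by $z$, and locally depends only on
$\rho$. The density on $\Omega$ is $-u'(\rho)/(2\pi\rho)$.
\end{theorem}

In terms of (\ref{eq:T}), the first relation in (\ref{eq:xy}) reads
$\rho=\frac{1-u}{u}\,|T_x(-u)T_y(-u)|$.

\begin{proof}
Here $F\cup\Gamma=\bR$. By Theorem \ref{thm:main}, we only have to
rewrite (\ref{eq:system}) and (\ref{eq:G}) for non-real $z$. The entry
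$m_{21}$ of $m=(h_1+h_2)^{-1}$ is real by the first expression in
(\ref{eq:system}), and is a real multiple of $z$ by the second. So it
vanishes, and after rescaling $m=\mathrm{diag}(1,r_1^2)$ with $r_1>0$.
Put $r_2=\rho/r_1$, $X=x/r_1$ and $Y=y/r_2$. Multiplication by
$\mathrm{diag}(1,1/r_1)$ turns the columns into $(1,X)^t$ and
$r_2(Y,e^{i\phi})^t$, turns $m$ into $1$, and leaves $\theta_z$
unchanged. The optimal matrices now have the form
\begin{equation}\label{eq:normal}
h_1=\begin{pmatrix}1-u&\kappa\\ \bar\kappa&u\end{pmatrix},\qquad
h_2=1-h_1,\qquad|\kappa|^2<u(1-u).
\end{equation}
Put $\beta_1=\re\kappa$, $\beta_2=-\re(\kappa e^{i\phi})$ and
\[
Q_1=1-u+2\beta_1X+uX^2,\qquad Q_2=1-u+2\beta_2Y+uY^2.
\]
The system becomes
\[
\tau(Q_1^{-1})=\tau(Q_2^{-1})=1,\qquad
\tau(XQ_1^{-1})=\tau(YQ_2^{-1})=0,
\]
since its remaining entries follow from $\tau(Q_jQ_j^{-1})=1$.

Let $w_j/r_j$ be the root of $1-u+2\beta_j\zeta+u\zeta^2$ in the upper
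half-plane. Then $|w_j|^2=r_j^2(1-u)/u$ and
$\beta_j=-\sqrt{u(1-u)}\cos\phi_j$. We have
\[
1+M_x(1/w_1)=(1-u)\,\tau(Q_1^{-1})-\frac{uw_1}{r_1}\,\tau(XQ_1^{-1}),
\]
and $w_1$ is not real. So the two equations for $Q_1$ are equivalent to
$M_x(1/w_1)=-u$. The same holds for $Q_2$. The relation $r_1r_2=\rho$
is the first part of (\ref{eq:xy}). The numbers $\beta_1,\beta_2$
determine $\kappa$, with
\[
|\kappa|^2\sin^2\phi=\beta_1^2+\beta_2^2+2\beta_1\beta_2\cos\phi.
\]
So the inequality in (\ref{eq:normal}) is the second part of
(\ref{eq:xy}). All these steps can be reversed.

Finally, (\ref{eq:G}) gives $z\,\partial\Phi(z)=1-u$. This is real, so
$\Phi$ and $u$ are locally radial, and
$\frac1\pi\bar\partial\bigl((1-u)/z\bigr)=-u'(\rho)/(2\pi\rho)$.
\end{proof}

\begin{example}
Let $x$ be standard semicircular, and let $y^2=1$ with
$\tau(y)=\lambda\in(-1,1)$. Then $w_1=i(1-u)/\sqrt u$ and
$uw_2^2+\lambda w_2+1-u=0$, which gives $\rho^2=1-u$. So $\mu_{xy}$ has
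density $1/\pi$ on
\[
\Omega=\{\rho e^{i\phi}\mid4\rho^2(1-\rho^2)\sin^2\phi>\lambda^2\}.
\]
This set has area $\pi(1-|\lambda|)$. The remaining mass $|\lambda|$
has a density on the real line, so the linear and planar parts in
Theorem \ref{thm:main} can occur together. This agrees with the
computation for pseudo-Hermitian random matrices in \cite{FR22}.
\end{example}

For the sum we obtain a rigorous form of the description proposed in
\cite{JN06}.

\begin{theorem}\label{thm:xiy}
The Brown measure of $x+iy$ has an atom of mass
$\nul(x-s)+\nul(y-t)-1$ at each of the finitely many points $s+it$
where this number is positive. The rest of it has a real-analytic,
strictly positive density on the open set $\Omega$. A point
$s+it\notin F$ belongs to $\Omega$ if and only if there are real
numbers $G_1,G_2,u$ and $r>0$, with $r^2(G_1^2+G_2^2)<u(1-u)$, such
that the elements
\begin{align*}
Q_1&=1-u-2G_1(x-s)+u(x-s)^2/r^2,\\
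Q_2&=u-2G_2(y-t)+(1-u)(y-t)^2/r^2
\end{align*}
satisfy
\[
\tau(Q_1^{-1})=\tau(Q_2^{-1})=1,\qquad
\tau(xQ_1^{-1})=s,\qquad\tau(yQ_2^{-1})=t.
\]
The numbers $G_1,G_2$ are determined by $s$ and $t$, and the density is
$\frac1{2\pi}(\partial_sG_1+\partial_tG_2)$.
\end{theorem}

\begin{proof}
Take $a=x$ and $b=iy$. Then $\Gamma=\emptyset$, and one of $a,b$ is not
a root of a quadratic polynomial. By Theorem \ref{thm:main} and
Proposition \ref{prop:atoms}, it remains to rewrite (\ref{eq:system})
and (\ref{eq:G}) at $z=s+it$.

The ratio $m_{21}/m_{11}$ is real by the first expression in
(\ref{eq:system}), and has real part $s$ by the second. So after
rescaling we have $gmg^*=1$, where
\[
g=\begin{pmatrix}1&0\\-s/r&1/r\end{pmatrix}\quad\mbox{for some }r>0.
\]
The new columns are $gA=(1,(x-s)/r)^t$ and $gB_z=(1,-i(y-t)/r)^t$, and
the optimal matrices take the form (\ref{eq:normal}). Write
$\kappa=-r(G_1-iG_2)$. Then $(gA)^*h_1(gA)=Q_1$ and
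$(gB_z)^*h_2(gB_z)=Q_2$. As in the preceding proof, the system is
equivalent to the four stated equations. Since
$g\theta_zg^{-1}=\theta_z/r$, formula (\ref{eq:G}) gives
$G=-\kappa/r=G_1-iG_2$. The density $\frac1\pi\bar\partial G$ is real,
so it equals $\frac1{2\pi}(\partial_sG_1+\partial_tG_2)$.
\end{proof}

\end{document}
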